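\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The Crow instability for 3D Euler equations]{Structure of the Green's kernel at long wavelengths and the Crow instability of vortex pairs for 3D incompressible Euler equations}
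\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the long-wave instability of two antiparallel vortex tubes, predicted by Crow in 1970, for the 3D incompressible Euler equations. The cores may be uniform or have any smooth positive compactly supported radial profile. If the ratio $\e$ of core radius to separation is small, the linearized equations have a positive eigenvalue throughout Crow's band of wavenumbers, apart from a small neighborhood of its upper endpoint. The eigenvalue obeys Crow's dispersion relation up to an error of order $\e^2$. The proof splits the Green's kernel of a reduced 2D problem into an explicit logarithmic part and a regular part, and uses its positivity to control the slow waves inside the cores. We also construct exact solutions that leave the pair along the unstable mode, which gives nonlinear instability in the energy norm.
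\end{abstract}

\maketitle

\section{Introduction and main results}

The velocity $\mathbf v$ and pressure $P$ of an ideal fluid filling $\R^3$ satisfy
\begin{equation}\label{euler}
\partial_t\mathbf v+(\mathbf v\cdot\nabla)\mathbf v=-\nabla P,\qquad \nabla\cdot\mathbf v=0 .
\end{equation}
We write points as $(x,z)\in\R^2\times\R$. Two straight parallel vortex tubes of opposite circulation form a $z$-independent solution which travels at constant speed. This paper concerns perturbations of such a pair that are periodic in $z$.

\subsection{The Crow instability}
Kelvin \cite{Ke} computed the vibrations of a single uniform vortex column in 1880. To explain the breakup of aircraft trailing vortices, Crow \cite{Cr} replaced the two tubes by curves moving under a truncated Biot--Savart law, and found that long mirror-symmetric bending waves grow exponentially. Widnall, Bliss and Zalay \cite{WBZ} and Moore and Saffman \cite{MS} treated general cores by formal asymptotics. The survey \cite{LLW} describes the experiments and computations.

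The prediction is as follows. Let the tubes have circulations $\pm\Gamma$, radius $a$ and separation $d$. Let $k$ be the wavenumber, and put $\e=a/d$, $\beta=kd$ and
\[
\chi=\beta K_1(\beta),\qquad \psi=\beta^2K_0(\beta)+\beta K_1(\beta),\qquad
\varpi=\frac{\beta^2}{2}\Big(\ln\frac{2}{\e\beta}-\gamma+A\Big).
\]
Here $K_0,K_1$ are modified Bessel functions and $\gamma$ is Euler's constant. The constant $A$, given in \eqref{A} below, equals $1/4$ for a uniform core. The predicted growth rate is
\begin{equation}\label{crow}
\frac{\Gamma}{2\pi d^2}\sqrt{\Lambda_1\Lambda_2},\qquad
\Lambda_1=1+\chi-\varpi,\qquad \Lambda_2=1-\psi+\varpi .
\end{equation}

Traveling pairs have been constructed by variational and perturbative methods \cite{Tu,HM}, and energy-maximizing pairs are orbitally stable under planar mirror-symmetric perturbations \cite{BNL}. For curved tubes, the filament law is known conditionally \cite{JS}, and there are many results under axial or helical symmetry, see \cite{CW,DDMW,AMY,GJZ,GHH}. These symmetries exclude Crow's perturbation. Antiparallel filaments have been studied rigorously in the model of Klein, Majda and Damodaran \cite{KMD,BFM}. For \eqref{euler} itself, the spectral results \cite{GS,AO} concern one circular column, where the variables separate. The short-wave criteria of \cite{FV,LH} apply to pairs and give growing wave packets for the linearized flow, but they give neither a bending eigenmode nor \eqref{crow}. We know of no published derivation of Crow's instability from \eqref{euler} that is not formal. Our purpose is to prove it.

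\subsection{2D displacement equation}
We choose units in which $a=1$ and $\Gamma=2\pi$. Then $d=1/\e$, $k=\e\beta$ and $\Gamma/(2\pi d^2)=\e^2$. Let $B_R$ be the disc of radius $R$ about the origin, $B=B_1$, $J(x_1,x_2)=(-x_2,x_1)$ and $\nabla^\perp=J\nabla$.

\begin{definition}
A \emph{core profile} is either $\omega_0=2\cdot\mathbf 1_B$, or a radial function $\omega_0\in C^\infty(\R^2)$ which is positive in $B$, vanishes outside $B$ and has integral $2\pi$.
\end{definition}

We fix a core profile and set
\begin{equation}\label{A}
A=\frac1{4\pi^2}\iint\ln\frac1{|x-y|}\,\omega_0(x)\omega_0(y)\,dxdy .
\end{equation}
Let $H_0=\frac1{2\pi}\ln|\cdot|*\omega_0$, $V=H_0'(r)$ and $\Omega_0=V/r$. Then $H_0=\ln r$ for $r\ge1$, and $\Omega_0$ is smooth and positive on $\overline B$.

Let $M=\operatorname{diag}(1,-1)$, and let $x^*=Mx-e_2/\e$ be the mirror image of $x$. The vorticity $\omega$ of a pair is positive in a domain $D\subset B_2$, satisfies $\omega(x^*)=-\omega(x)$, and vanishes outside $D\cup D^*$. Put
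\[
\Psi(x)=\frac1{2\pi}\int_D\ln|x-y|\,\omega(y)dy,\qquad
\Psi^*(x)=\frac1{2\pi}\int_D\ln|e_2+\e(x-My)|\,\omega(y)dy ,
\]
noting that $e_2+\e(x-My)=\e(x-y^*)$. The velocity is $v=\nabla^\perp(\Psi-\Psi^*)$. In a frame moving with velocity $We_1$ it becomes
\[
U=v-We_1=\nabla^\perp H,\qquad H=\Psi-\Psi^*+Wx_2+\text{const}.
\]
If $H=0$ on $\partial D$ and $\omega$ is a function of $H$ in $D$, then $v(x-Wte_1)$ solves \eqref{euler}. Proposition \ref{pair} gives such a solution with core $O(\e^2)$-close to $\omega_0$. We call it the \emph{thin pair} with profile $\omega_0$.

Let $\T=\R/(2\pi/k)\mathbb Z$, and let $\mathbb P$ be the Leray projection in $L^2(\R^2\times\T)$. The eigenvalue problem for the linearized Euler equations is
\begin{equation}\label{lin}
\lambda u+\mathbb P(U\cdot\nabla u+u\cdot\nabla U)=0,\qquad u=\mathbb Pu ,
\end{equation}
understood in distributions. We seek $u$ among Arnold's isovortical variations \cite{AK}, that is, $u=\mathbb P(e^{ikz}\xi\times\omega e_3)$, where $\xi$ is a horizontal displacement of the cores.

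For a planar field $f$ supported in $B_2$, define $f^e(x)=f(x)+Mf(x^*)$. Fields on $D$ are first extended by zero. Let $P_k$ be the Fourier multiplier $I-p\otimes p/(|p|^2+k^2)$ on $\R^2$, and put
\[
\cP_k\eta=\big(P_k(\omega\eta)^e\big)\big|_D,\qquad L_U\xi=U\cdot\nabla\xi-\xi\cdot\nabla U .
\]
We will see in Section 5 that \eqref{lin} follows from the 2D equation
\begin{equation}\label{disp}
\lambda\xi+L_U\xi+\cP_kJ\xi=0\quad\text{in }D .
\end{equation}

\subsection{Main results}
Cao and Wan \cite{CW} split the Green's function of the 2D operator governing helical flows into an explicit symmetric logarithmic kernel and a regular remainder. On a thin core, the logarithmic kernel then produces the binormal motion. We use a similar splitting for the 2D problem obtained by fixing a wavenumber along the tubes. The relevant logarithm now lies in the difference $P_k-P_0$.

\begin{theorem}\label{green}
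Let $0<\e\le1/10$, $0<\beta\le1$ and $k=\e\beta$. The map $f\mapsto((P_k-P_0)f^e)|_{B_2}$ is a nonnegative self-adjoint operator on $L^2(B_2)$ with kernel
\begin{equation}\label{kernel}
\begin{split}
S_k(x,y)={}&\frac{k^2}{4\pi}\left[\Big(\ln\frac{2}{k|x-y|}-\gamma+\frac12\Big)I-\frac{(x-y)\otimes(x-y)}{|x-y|^2}\right]\\
&+\frac{\e^2}{2\pi}\operatorname{diag}(1-\chi,1-\psi)+\ell(x-My)+O(k^2\e^2+k^4|\ln k|).
\end{split}
\end{equation}
Here $\ell$ is a linear matrix-valued map of norm $O(k^2\e)$.
\end{theorem}

The second theorem justifies \eqref{crow}.

\begin{theorem}[Spectral instability]\label{spec}
For every core profile there exist $\e_0,C_0>0$ such that the thin pair with $0<\e<\e_0$ has the following property. If $0<\beta\le1$ and $\Lambda_1>C_0\e^2$, then \eqref{lin} with $k=\e\beta$ has a nonzero mirror-symmetric solution $u=\hat u(x)e^{ikz}$, $\hat u\in L^2(\R^2)$, with a real eigenvalue $\lambda=\e^2\sigma>0$ satisfying
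\begin{equation}\label{rate}
|\sigma^2-\Lambda_1\Lambda_2|\le C_0\e^2\Lambda_2 .
\end{equation}
The vorticity of $u$ is supported in the closed cores.
\end{theorem}

\begin{remark}
The series of $K_0$ and $K_1$ give
\begin{equation}\label{L2}
\Lambda_2=\tfrac12\beta^2(|\ln\e|+O(1)),\qquad 0<\beta\le1 .
\end{equation}
For small $\e$, the function $\Lambda_1$ decreases on $(0,1]$ from $2$ to a negative value. Hence the theorem covers a whole interval $0<\beta<\beta_\e$, with $\beta_\e\sim2|\ln\e|^{-1/2}$. The largest growth rate is asymptotic to $\Gamma/(2\pi d^2)$. Since the error is a power of $\e$, \eqref{rate} also confirms the Bessel functions and the constant $A$ in \eqref{crow}.
\end{remark}

The main difficulty is that each core carries infinitely many axisymmetric waves, whose frequencies accumulate at zero. So there is no spectral gap that separates the two rigid displacements of a core from all other modes. We write \eqref{disp} in a symmetric form and identify the space of these slow waves exactly, also for the deformed core. The positivity in Theorem \ref{green} makes the problem coercive on this space, in a norm depending on $\lambda$ and $k$. What remains is a $2\times2$ determinant, which we evaluate by \eqref{kernel}.

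The last theorem shows that the nonlinear equations follow the growing mode. Let $O=(D\cup D^*)\times\T$.

\begin{theorem}[Nonlinear instability]\label{nonlin}
Let $\e,k,\lambda,u$ be as in Theorem \ref{spec}, and let $m\ge1$, $0<\alpha<1$. There is a solution $\mathbf v$ of \eqref{euler} on $\R^2\times\T\times(-\infty,t_0]$, Lipschitz in space and of finite energy, such that in the moving frame:
\begin{enumerate}
\item its vorticity is the push-forward of $\omega e_3$ by volume-preserving maps $X_t$, with $\|X_t-\id\|_{C^{m,\alpha}(\overline O)}\le Ce^{\lambda t}$;
\item $\|\mathbf v(t)-v-e^{\lambda t}\operatorname{Re}u\|_{L^2}\le Ce^{3\lambda t/2}$.
\end{enumerate}
Consequently there is $\delta_0>0$ with the following property. For every small $\delta>0$, some solution starts $\delta$-close to the pair in both of these norms, and at a time $\lambda^{-1}|\ln\delta|+O(1)$ has $L^2$ distance at least $\delta_0$ from every $z$-independent field.
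\end{theorem}

\begin{remark}
For smooth profiles these solutions are classical. The constants in Theorem \ref{nonlin} depend on $\e$ and $k$. We do not follow the tubes until they meet, and we do not claim that Crow's mode grows faster than all short waves.
\end{remark}

Section 2 proves Theorem \ref{green} and a lemma on potentials of moving domains. The pairs are constructed in Section 3. Section 4 analyzes the operators in \eqref{disp} as $\e\to0$. Theorems \ref{spec} and \ref{nonlin} are proved in Sections 5 and 6.

\section{Expansion of the Green's kernel}

\begin{proof}[Proof of Theorem \ref{green}]
The multiplier of $P_k-P_0$ is
\begin{equation}\label{symbol}
\frac{k^2}{|p|^2+k^2}\,\frac{p\otimes p}{|p|^2}\ge0 .
\end{equation}
This operator commutes with the reflection, so
\[
\int_{B_2}(P_k-P_0)f^e\cdot\bar g=\frac12\int_{\R^2}(P_k-P_0)f^e\cdot\overline{g^e}.
\]
This proves symmetry and nonnegativity.

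Let $G_k=\frac1{2\pi}K_0(k|x|)$ and $G_0=-\frac1{2\pi}\ln|x|$ be the fundamental solutions of $k^2-\Delta$ and $-\Delta$. Since $P_kf=f+\nabla^2G_k*f$, we have
\[
S_k(x,y)=s_k(x-y)+s_k(x-y^*)M,\qquad s_k=\nabla^2(G_k-G_0)=k^2s_1(k\,\cdot).
\]
There are entire functions $a_1,a_2$ such that
\[
K_0(t)+\ln t=\ln2-\gamma+\frac{t^2}4\Big(\ln\frac2t+1-\gamma\Big)+t^4\big(a_1(t^2)\ln t+a_2(t^2)\big).
\]
Differentiating, we find for $0<|x|\le2$
\[
s_1(x)=\frac1{4\pi}\Big[\Big(\ln\frac2{|x|}-\gamma+\frac12\Big)I-\frac{x\otimes x}{|x|^2}\Big]+O\big(|x|^2(1+|\ln|x||)\big),
\]
and $|\nabla^js_1(x)|\le C|x|^{-j}$ for $j=1,2$. Thus $s_k(x-y)$ equals the first line of \eqref{kernel} up to $O(k^4|\ln k|)$.

The Hessian of a radial function $F$ at $re_2$ is $\operatorname{diag}(F'/r,F'')$. Using $K_0'=-K_1$ and $K_0''=K_0+K_1/t$, we get
\[
s_k(e_2/\e)=\frac{\e^2}{2\pi}\operatorname{diag}(1-\chi,\psi-1).
\]
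Within distance $4$ of $e_2/\e$ we have $|\nabla^js_k|\le Ck^2\e^j$ for $j=1,2$. Since $x-y^*=e_2/\e+x-My$, Taylor's formula gives the second line of \eqref{kernel}.
\end{proof}

We will use the classical Schauder estimates for transmission problems, which follow from \cite{ADN} by flattening and reflecting the interface. Let $\mathcal O=\mathcal O'\times\T$, where $\mathcal O'\subset\R^2$ is bounded, open and of class $C^{m,\alpha}$, $m\ge1$. Call a function \emph{piecewise} $C^{m,\alpha}$ if it is locally $C^{m,\alpha}$ up to $\partial\mathcal O$ from each side. If $w\in H^1_{loc}$ and $\Delta w=\dv F$ with $F$ piecewise $C^{m-1,\alpha}$, then $w$ is piecewise $C^{m,\alpha}$, with the corresponding local estimate. If $\partial\mathcal O$ is smooth and $\Delta w$ is piecewise $C^{m,\alpha}$, then $w$ is piecewise $C^{m+2,\alpha}$.

For compactly supported $F$ on $\R^2\times\T$, we denote by $\Delta^{-1}\dv F$ the solution that vanishes at infinity.

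\begin{lemma}\label{analytic}
Let $\mathcal O$ be smooth. For $X=\id+\xi$ with $\xi$ small in $C^{m,\alpha}(\overline{\mathcal O})$, and for $g\in C^{m-1,\alpha}(\overline{\mathcal O})$, put $w=\Delta^{-1}\dv(\mathbf 1_{X(\mathcal O)}\,g\circ X^{-1})$. Then $w$ is Lipschitz, and the map $(\xi,g)\mapsto w\circ X\in C^{m,\alpha}(\overline{\mathcal O})$ is analytic.
\end{lemma}

\begin{proof}
Extend $\xi$ by a bounded linear operator to a $C^{m,\alpha}$ field supported in a fixed compact set. Then $X$ is a diffeomorphism of $\R^2\times\T$. With $Q=(\det DX)DX^{-1}$, the function $\tilde w=w\circ X$ satisfies
\begin{equation}\label{pull}
\Delta\tilde w=\dv\big[(I-Q\,DX^{-T})\nabla\tilde w+\mathbf 1_{\mathcal O}Qg\big].
\end{equation}
The matrix $I-Q\,DX^{-T}$ is compactly supported, analytic in $\xi$, and small in $C^{m-1,\alpha}$. Hence \eqref{pull} is solved by a Neumann series. The series converges in the norm $\|\nabla\tilde w\|_{L^2}$, and in the piecewise $C^{m,\alpha}$ norm on any large bounded cylinder. Both assertions follow.
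\end{proof}

\section{Steady setting: Existence and profile of vortex pairs}

In Sections 3--5, $\e$ is small, and constants depend only on $\omega_0$ unless stated otherwise. For the uniform core, $\omega_0'$ denotes the measure $-2\delta_{r=1}$.

\begin{lemma}\label{nondeg}
Let $n\ne0$. Suppose that $\varphi(r)e^{in\theta}$ has gradient in $L^2(\R^2)$ and lies in the kernel of $\Delta-\omega_0'/V$. Then $\varphi=0$ if $|n|\ge2$, and $\varphi$ is a multiple of $V$ if $|n|=1$.
\end{lemma}

\begin{proof}
The positive function $V$ satisfies $(rV')'-V/r=r\omega_0'$. Hence $p=\varphi/V$ satisfies $(rV^2p')'=(n^2-1)V^2p/r$. The function $\varphi e^{in\theta}$ is smooth near the origin, and $\varphi$ is a multiple of $r^{-|n|}$ for $r>1$. So we may multiply by $\bar p$ and integrate without boundary terms:
\[
\int_0^\infty V^2\Big(r|p'|^2+\frac{n^2-1}{r}|p|^2\Big)dr=0 .\qedhere
\]
\end{proof}

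The existence of thin pairs is known, and for uniform cores the argument below is a version of that in \cite{HM}. We include it to obtain the estimates we need. For a smooth profile, $\omega_0$ and $H_0$ are smooth functions of $r^2$, and $dH_0/d(r^2)>0$. Thus $\omega_0=f(H_0)$ for a smooth $f$ which is positive on $(-\infty,0)$ and zero on $[0,\infty)$. For the uniform core we take $f=2$, and when comparing with $H$ we continue $H_0|_B$ as the polynomial $(|x|^2-1)/2$.

\begin{proposition}\label{pair}
For small $\e$ there is a pair with $W=\e+O(\e^2)$ and the following properties. The boundary $\partial D$ is smooth and $O(\e^2)$-close to $\partial B$ in $C^2$. The function $H$ is smooth on $\overline D$ and vanishes on $\partial D$. Moreover
\[
\|H-H_0\|_{C^2(\overline D)}=O(\e^2),\qquad \int_D\omega=2\pi,\qquad \omega=f(H)(1+g(H))\ \text{ in }D,
\]
where $g=O(\e^2)$ is smooth, and $g=0$ for the uniform core.
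\end{proposition}

\begin{proof}
Write $W=\e+w$. For the radial core $\omega_0$ we have $\Psi^*=\ln|e_2+\e x|=\e x_2+O(\e^2)$.

\emph{Uniform core.} Let $\rho\in C^{2,\alpha}(\partial B)$ be small and even in $x_1$, with Fourier modes $|n|\ge2$ only. The domain $D=\{|x|^2<1+2\rho(\theta)\}$ has area $\pi$. Write $D=X(B)$, where $X-\id$ is obtained from $(\sqrt{1+2\rho}-1)e_r$ by a linear extension operator. By Lemma \ref{analytic},
\[
F(\rho,w,\e)=\partial_\theta\big(H\circ X|_{\partial B}\big)
\]
is a smooth map near the origin, with values in the functions in $C^{1,\alpha}(\partial B)$ that are odd in $x_1$. At the origin, $\partial_wF=\cos\theta$ and
\[
\partial_\rho F[\rho]=\partial_\theta\Big(\rho+\frac1\pi\int_0^{2\pi}\ln|e^{i\theta}-e^{i\theta'}|\,\rho(\theta')d\theta'\Big).
\]
The latter is the multiplier $i(n-\operatorname{sgn}n)$, an injective compact perturbation of $\partial_\theta$ on the modes $|n|\ge2$. So $\partial_{(\rho,w)}F$ is an isomorphism. Since $F(0,0,\e)=O(\e^2)$, the implicit function theorem gives a zero with $(\rho,w)=O(\e^2)$. The bound on $H$ follows from Lemma \ref{analytic}. Finally, if $\partial D\in C^{m,\alpha}$, then $\nabla H\in C^{m,\alpha}(\overline D)$. As $\nabla H$ is a nonvanishing normal field on $\partial D$, we get $\partial D\in C^{m+1,\alpha}$. This proves smoothness.

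\emph{Smooth core.} For $H\in C(\overline B_2)$ even in $x_1$ and $g\in C_c^\infty(\R)$, put $\omega=f(H)(1+g(H))$ on $B_2$ and
\[
F(H,w,g,\e)=\Big(H-\Psi+\Psi^*-Wx_2,\ \int_{B_2}\omega-2\pi\Big).
\]
At $(H_0,0,0,0)$, the derivative of the first component in $H$ is the identity plus a compact operator. We claim that the derivative of $F$ in $(H,w,g)$ is onto. Suppose that $(\nu,a)$ annihilates its range, where $\nu$ is a measure even in $x_1$ and $a\in\R$. With $\varphi=-G_0*\nu-a$, this means
\[
\nu=f'(H_0)\varphi\,dx,\qquad \int\varphi\,\omega_0\,g(H_0)=0\ \text{ for all }g,\qquad \int x_2\,d\nu=0 .
\]
By the second relation, the radial part of $\varphi$ vanishes in $B$. Hence the radial part of $\nu$ vanishes and $a=0$. Since $f'(H_0)=\omega_0'/V$, Lemma \ref{nondeg} shows that $\nu$ is a multiple of $\partial_2\omega_0$. The third relation gives $\nu=0$, proving the claim.

Finitely many functions $g$ suffice for surjectivity. We apply the implicit function theorem on a complement of the kernel. As $F(H_0,0,0,\e)=O(\e^2)$, we obtain a zero with $(H-H_0,w,g)=O(\e^2)$. Elliptic regularity gives smoothness and the $C^2$ bound, and we take $D=\{H<0\}\cap B_2$.
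\end{proof}

In both cases $U$ is bounded and Lipschitz on $\R^2$. We next straighten the streamlines in the core.

\begin{lemma}\label{coord}
There is a bi-Lipschitz map $\Phi:B\to D$ with $\|\Phi-\id\|_{W^{1,\infty}}=O(\e^2)$ such that $H\circ\Phi$ is a strictly increasing function of $r$, and
\[
\omega\circ\Phi=(1+O(\e^2))\,\omega_0,\qquad (U\cdot\nabla h)\circ\Phi=(1+O(\e^2))\,\Omega_0\,\partial_\theta(h\circ\Phi).
\]
\end{lemma}

\begin{proof}
The function $H$ has its minimum at a point $x_0=O(\e^2)$. Fix a smooth function $\kappa$ equal to $1$ near $H_0(0)$ and to $0$ near $0$, and put $\tilde H=H+(H_0(0)-H(x_0))\kappa(H)$. Since $D$ is convex, Proposition \ref{pair} gives
\[
\nabla\tilde H(x_0+y)=\nabla H_0(y)+O(\e^2|y|),\qquad \tilde H(x_0+y)=H_0(y)+O(\e^2|y|^2).
\]
For $x=x_0+se^{i\theta}\in D$, define $r$ by $H_0(r)=\tilde H(x)$, and set $\Phi^{-1}(x)=re^{i\theta}$. Since $H_0'=r\Omega_0$, we get $r=s(1+O(\e^2))$ and $\nabla r=\nabla s+O(\e^2)$. This gives the bound on $\Phi$. Also $U\cdot\nabla r=0$ and $U\cdot\nabla\theta=\Omega_0(r)+O(\e^2)$. Finally $f(H)=(1+O(\e^2))f(\tilde H)$, because $f(H)$ is bounded below where $\tilde H\ne H$.
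\end{proof}

From now on $r$ and $\Omega_0=\Omega_0(r)$ are also regarded as functions on $D$. The lemma implies
\begin{equation}\label{center}
\int_Dx\,\omega\,dx=O(\e^2).
\end{equation}

\begin{lemma}\label{flow}
Let $\Theta_t$ be the flow of $U$. For every $j$, the norm $\|\Theta_t\|_{C^j(\overline D)}$ grows at most polynomially in $|t|$.
\end{lemma}

\begin{proof}
Every $x\in\overline D\setminus\{x_0\}$ is periodic, with period $\tau\le C$. The matrix $N=D\Theta_\tau(x)$ is bounded, has determinant one and fixes $U(x)\neq0$. Hence $(N-I)^2=0$ and $N^n=I+n(N-I)$. It follows that $|D\Theta_t|\le C(1+|t|)$ on $\overline D$. Each higher derivative solves the variational equation with a source that is polynomial in the lower ones. Duhamel's formula and induction finish the proof.
\end{proof}

Thus, for $\operatorname{Re}\zeta>0$, the operators
\begin{equation}\label{res}
(\zeta+U\cdot\nabla)^{-1}h=\int_0^\infty e^{-\zeta t}h\circ\Theta_{-t}\,dt,\qquad
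(\zeta+L_U)^{-1}\xi=\int_0^\infty e^{-\zeta t}(\Theta_t)_*\xi\,dt
\end{equation}
are bounded and analytic in $\zeta$ on $L^2(D,\omega dx)$ and on the Sobolev and H\"older spaces over $D$.

\section{Asymptotic behavior of the linearized operator}

Let $\cH$ be the space of planar fields on $D$ with scalar product $\ip{\eta}{\eta'}=\int_D\eta\cdot\eta'\,\omega\,dx$ and norm $\|\cdot\|$. We take real fields, and complexify only for Fourier series and resolvents. Put $\eta=J\xi$. Since $\nabla U=J\nabla^2H$ and $J\nabla^2HJ=\nabla^2H-\omega I$ in $D$, equation \eqref{disp} becomes
\begin{equation}\label{pencil}
(\cA+S-\lambda J)\eta=0,
\end{equation}
where
\[
\cA=-J\,U\cdot\nabla+\nabla^2H-\omega+\cP_0,\qquad S=\cP_k-\cP_0 .
\]
The flow preserves $\omega\,dx$, so $U\cdot\nabla$ is skew-adjoint on $\{\eta\in\cH:U\cdot\nabla\eta\in\cH\}$. It commutes with $J$, and the other terms of $\cA$ are bounded and symmetric. Hence $\cA$ is self-adjoint on this domain. By Theorem \ref{green}, $S\ge0$.

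\subsection{The planar operator}
Let $\cT$ be the space of constant fields, and let $\cR$ be the closed subspace of fields $b=h(H)\nabla H\in\cH$. For $b\in\cR$ we have
\begin{equation}\label{bg}
\omega b=\nabla g,\qquad g\in H^1_0(D),\quad g\text{ a function of }H .
\end{equation}
In particular $\cR\perp\cT$. Let $\cY=(\cT\oplus\cR)^\perp$, and let $\Pi$ be the orthogonal projection onto $\cY$. Since $Jb$ is pointwise orthogonal to $\nabla H$, we have
\[
J\cT=\cT,\qquad J\cR\subset\cY .
\]

\begin{lemma}\label{ident}
The spaces $\cT$, $\cR$ and $J\cR$ lie in the domain of $\cA$. For $b\in\cR$,
\begin{equation}\label{Ab}
\cA b=0,\qquad \cA Jb=2\nabla^2H\,Jb=2\Omega_0Jb+O(\e^2|b|).
\end{equation}
Moreover
\begin{equation}\label{Ac}
\cA e_2=0,\qquad \cA e_1=-2\e^2e_1+O(\e^3),\qquad \frac1{2\pi}\ip{\cA e_1}{e_1}=-2\e^2+O(\e^4).
\end{equation}
\end{lemma}

\begin{proof}
We have $U\cdot\nabla b=\nabla^2H\,Jb\in\cH$. Therefore
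\[
-J\,U\cdot\nabla b=(\omega-\nabla^2H)b,\qquad -J\,U\cdot\nabla(Jb)=\nabla^2H\,Jb .
\]
By \eqref{bg}, $(\omega b)^e$ is a gradient and $(\omega Jb)^e$ is divergence free on $\R^2$. So $\cP_0b=0$ and $\cP_0Jb=\omega Jb$. This proves the exact identities in \eqref{Ab}. The estimate follows from $\nabla^2H_0\,e_\theta=\Omega_0e_\theta$, since $Jb$ is parallel to $e_\theta+O(\e^2)$.

For a constant $c$ we have $\cP_0c=\omega c-\nabla^2\Psi\,c-\nabla^2\Psi^*Mc$. Hence
\[
\cA c=-\nabla^2\Psi^*(I+M)c=-\frac{\e^2c_1}{\pi}\int_D(\nabla\partial_1\ln|\cdot|)\big(e_2+\e(x-My)\big)\,\omega(y)dy .
\]
The first factor in the integrand equals $e_1$ at $\e=0$. Taylor's formula and \eqref{center} give \eqref{Ac}.
\end{proof}

\begin{lemma}\label{gap}
The operator $\Pi\cA|_{\cY}$ is invertible, and the norm of its inverse is bounded independently of $\e$.
\end{lemma}

\begin{proof}
\emph{Step 1: the radial core.} On $\cH_0=L^2(B,\omega_0dx)$ consider
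\[
\cA^0\eta=-J\Omega_0\partial_\theta\eta+(\nabla^2H_0-\omega_0)\eta+P_0(\omega_0\eta)=L\xi+P_0(\omega_0J\xi).
\]
Here $\eta=J\xi$, $L=L_{\nabla^\perp H_0}$, and $\partial_\theta$ acts on Cartesian components. We claim that $\ker\cA^0$ is spanned by the constants and the fields $h(r)e_r$, and that $\|\cA^0\eta\|\ge c\|\eta\|$ on its orthogonal complement.

The operator preserves the modes $(h_1(r)e_r+h_2(r)e_\theta)e^{in\theta}$. For $n=0$, the computation for \eqref{Ab} shows that it vanishes on $h_1e_r$ and multiplies $h_2e_\theta$ by $2\Omega_0$. For $n\ne0$,
\[
L\xi=in\Omega_0\xi-r\Omega_0'\,\xi_re_\theta ,
\]
so $\|L^{-1}\|\le C/|n|$. This gives a uniform lower bound for all large $|n|$.

Now fix $n\ne0$ and let $K=L^{-1}P_0\omega_0J$. We have $P_0(\omega_0J\xi)=-\nabla^\perp\varphi$, where $\varphi$ has mode $n$ and $\nabla\varphi\in L^2(\R^2)$. Thus $K\xi=-\nabla^\perp h$ with $h=\varphi/(in\Omega_0)\in H^1(B)$, and
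\[
K^2\xi=L^{-1}P_0\big[\mathbf 1_B\big(\nabla(\omega_0h)-h\nabla\omega_0\big)\big],
\]
where the derivatives are taken in $B$. The first term depends only on the trace of $h$, so it has rank at most one. The second is compact by Rellich's theorem. Hence $K^2$ is compact, and $I+K$ is Fredholm.

It remains to find the kernel. If $\xi+K\xi=0$, then $\xi=\nabla^\perp h$ and $\xi_r=-\varphi/V$. Therefore
\[
\Delta\varphi=-\dv(\omega_0\xi)=\omega_0'\varphi/V .
\]
By Lemma \ref{nondeg}, either $\xi=0$, or $|n|=1$ and $h$ is linear, so that $\xi$ is constant. Constants do lie in the kernel, by the computation for \eqref{Ac}. The claim follows.

\emph{Step 2: the deformed core.} For $\eta$ in the domain of $\cA$, let $\tilde\eta=\eta\circ\Phi$. Then $\|\tilde\eta\|_{\cH_0}=(1+O(\e^2))\|\eta\|$. Extend $\Phi$ to $\R^2$ with $D\Phi=I+O(\e^2)$. Changing variables in $\Delta w=\dv F$ as in \eqref{pull}, we get
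\[
\|(P_0F)\circ\Phi-P_0(F\circ\Phi)\|_{L^2}\le C\e^2\|F\|_{L^2}.
\]
The mirror part of $\cP_0$ has a kernel of size $O(\e^2)$. With Lemma \ref{coord} this yields, in $\cH_0$,
\[
\|(\cA\eta)\circ\Phi-\cA^0\tilde\eta\|\le C\e^2(\|\partial_\theta\tilde\eta\|+\|\tilde\eta\|)\le C\e^2(\|\cA^0\tilde\eta\|+\|\tilde\eta\|).
\]
Let $\eta\in\cY$. It is orthogonal to the constants and to all fields $h(r)\nabla r$, and $\nabla r=e_r+O(\e^2)$. So the projection of $\tilde\eta$ onto $\ker\cA^0$ is $O(\e^2\|\eta\|)$. Step 1 gives $\|\cA\eta\|\ge c\|\eta\|$.

By Lemma \ref{ident}, $\cA(I-\Pi)$ is bounded with norm $O(\e^2)$. Hence $\Pi\cA|_\cY$ is self-adjoint, and $\|\Pi\cA\eta\|\ge(c-C\e^2)\|\eta\|$ on its domain. This proves the lemma.
\end{proof}

\subsection{The three-dimensional correction}
Here and in Section 5 we assume $0<\beta\le1$ and $\Lambda_1>0$. Since $0<\chi\le1$ and $\chi\le\psi$, we have $0<\varpi<2$ and $\Lambda_1+\Lambda_2\le2$. Together with \eqref{L2}, this gives
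\begin{equation}\label{range}
k^2|\ln k|\le C\e^2,\qquad \Lambda_1\le2,\qquad \beta^2\le\Lambda_2\le2 .
\end{equation}

\begin{lemma}\label{Slem}
We have $\|S\|\le C\e^2$. For $c,c'\in\cT$ and $b\in\cR$,
\begin{gather}
\|\Pi Sc\|\le Ck^2|c|,\label{S1}\\
\frac1{2\pi}\ip{Sc}{c'}=\e^2\big[(1-\chi+\varpi)c_1c_1'+(1-\psi+\varpi)c_2c_2'\big]+O(k^2\e^2|c||c'|),\label{S2}\\
|\ip{Sb}{c}|\le Ck\e\,\ip{Sb}{b}^{1/2}|c| .\label{S3}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{kernel} and \eqref{range}, $S_k$ is a constant matrix of size $O(\e^2)$ plus a kernel bounded by $Ck^2(1+|\ln|x-y||)$. This gives the bound on $\|S\|$ and \eqref{S1}.

For \eqref{S2}, average \eqref{kernel} against the probability measure $\omega(x)\omega(y)\,dxdy/(4\pi^2)$ on $D\times D$. By the change of variables $\Phi$, the average of $-\ln|x-y|$ is $A+O(\e^2)$, and the average of $(x-y)\otimes(x-y)/|x-y|^2$ is $I/2+O(\e^2)$. By \eqref{center}, the average of $\ell(x-My)$ is $O(k^2\e^3)$. Multiplying by $2\pi$ gives \eqref{S2}.

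For \eqref{S3}, take $g$ from \eqref{bg}, extend it by zero, and put $g^e(x)=g(x)+g(x^*)$. By \eqref{symbol}, $Sb=k^2\nabla G_k*g^e$. Since $-\Delta G_k=\delta-k^2G_k$,
\begin{equation}\label{Sbb}
\ip{Sb}{b}=k^2\|g\|_{L^2}^2-k^4\int_Dg\,(G_k*g^e)\ge k^2(1-Ck^2|\ln k|)\|g\|_{L^2}^2\ge\frac{k^2}2\|g\|_{L^2}^2 .
\end{equation}
On the other hand,
\[
\ip{Sb}{c}=k^2c\cdot\int_Dg(y)\int_D\big[\nabla G_k(x-y)+\nabla G_k(x-y^*)\big]\omega(x)\,dx\,dy .
\]
Here $\nabla G_k(x-y^*)=O(\e)$ and $\nabla(G_k-G_0)(x-y)=O(k^2|\ln k|)$. So the inner integral equals $\nabla\Psi(y)+O(\e)=\nabla H(y)+O(\e)$. The field $g\nabla H$ is the gradient of a function of $H$ which vanishes on $\partial D$, so its integral is zero. Hence $|\ip{Sb}{c}|\le Ck^2\e\|g\|_{L^2}|c|$, and \eqref{S3} follows from \eqref{Sbb}.
\end{proof}

\section{Proof of Theorem \ref{spec}}

Let $\lambda=\e^2\sigma$ with $0<\sigma\le3$, and put
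\[
\cK=\cA+S-\lambda J,\qquad \cK^*=\cA+S+\lambda J .
\]
All estimates below are uniform in $\sigma$ and $\beta$.

\emph{Step 1: elimination of $\cY$.} Since $\|S-\lambda J\|\le C\e^2$, Lemma \ref{gap} shows that $Y=(\Pi\cK|_\cY)^{-1}$ exists and $\|Y\|\le C$. On $\cT\oplus\cR$ define the bounded bilinear form
\[
E(p,q)=\ip{\cK p}{q}-\ip{Y\Pi\cK p}{\Pi\cK^*q}.
\]
If $p\ne0$ and $E(p,\cdot)=0$, then $\eta=p-Y\Pi\cK p$ is a nonzero solution of \eqref{pencil}.

\emph{Step 2: coercivity on $\cR$.} For $b\in\cR$ let
\[
\|b\|_*^2=\ip{Sb}{b}+\lambda^2\|b\|^2 .
\]
Since $S\ge0$, we have $\|Sb\|\le\|S\|^{1/2}\ip{Sb}{b}^{1/2}\le C\e\|b\|_*$. By \eqref{Ab},
\begin{equation}\label{Kb}
\cK b=Sb-\lambda Jb,\qquad \cK^*b=Sb+\lambda Jb ,
\end{equation}
and both have norm at most $C\|b\|_*$. Apply \eqref{Ab} to $b'=b/(2\Omega_0)\in\cR$. It gives $\Pi\cK Jb'=Jb+O(\e^2\|b\|)$, that is,
\[
YJb=\frac{Jb}{2\Omega_0}+O(\e^2\|b\|).
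\]
As $\ip{Jb}{b}=0$ and $\Omega_0$ is positive and bounded, we conclude that
\begin{equation}\label{coer}
E(b,b)=\ip{Sb}{b}+\lambda^2\ip{YJb}{Jb}+O(\e\|b\|_*^2)\ge C^{-1}\|b\|_*^2 .
\end{equation}

\emph{Step 3: elimination of $\cR$.} For $c\in\cT$ put $\vartheta(c)=\e^3|c_1|+k\e|c|$. Since $\Pi Jc=0$, \eqref{Ac} and \eqref{S1} give
\[
\|\Pi\cK c\|+\|\Pi\cK^*c\|\le C\vartheta(c).
\]
By \eqref{Kb} and $Jb\perp c$, we have $\ip{\cK b}{c}=\ip{\cK c}{b}=\ip{Sb}{c}$. So \eqref{S3} gives
\[
|E(b,c)|+|E(c,b)|\le C\vartheta(c)\|b\|_* .
\]
By \eqref{coer} and the Lax--Milgram lemma, there is a unique $b(c)\in\cR$ such that $E(c+b(c),\cdot)$ vanishes on $\cR$. It is linear in $c$, continuous in $\sigma>0$, and $\|b(c)\|_*\le C\vartheta(c)$. Therefore
\begin{equation}\label{eff}
E(c+b(c),c')=\ip{\cK c}{c'}+O\big(\vartheta(c)\vartheta(c')\big),\qquad c,c'\in\cT .
\end{equation}

\emph{Step 4: the determinant.} Let $\mathbf m(\sigma)$ be the real matrix with entries
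\[
m_{ij}=\frac{E(e_j+b(e_j),e_i)}{2\pi\e^2}.
\]
We have $\vartheta(e_1)\le2\e^2$ and $\vartheta(e_2)=\e^2\beta$. Also $\ip{\cA e_1}{e_2}=\ip{e_1}{\cA e_2}=0$. By \eqref{eff}, \eqref{Ac} and \eqref{S2},
\[
\mathbf m(\sigma)=\begin{pmatrix}-\Lambda_1+O(\e^2)&\sigma+O(\e^2\beta)\\ -\sigma+O(\e^2\beta)&\Lambda_2+O(\e^2\beta^2)\end{pmatrix}.
\]
In view of \eqref{range},
\[
|\det\mathbf m(\sigma)-(\sigma^2-\Lambda_1\Lambda_2)|\le C_1\e^2(\Lambda_2+\sigma^2).
\]
Take $C_0=5C_1$, assume $\Lambda_1>C_0\e^2$, and define $\sigma_\pm>0$ by $\sigma_\pm^2=\Lambda_2(\Lambda_1\pm C_0\e^2)$. For small $\e$ we have $\sigma_\pm^2\le3\Lambda_2\le6$. Hence $\det\mathbf m(\sigma_-)<0<\det\mathbf m(\sigma_+)$. By continuity, $\mathbf m(\sigma)c=0$ for some $\sigma\in(\sigma_-,\sigma_+)$ and $c\ne0$. This $\sigma$ satisfies \eqref{rate}. Step 1 with $p=c+b(c)$ gives a nonzero solution $\xi=-J\eta\in\cH$ of \eqref{disp}.

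\emph{Step 5: return to the Euler equations.} Extend $\xi$ to $D^*$ by $\xi(x^*)=M\xi(x)$. Since $\omega$ is odd and $JM=-MJ$, we have $\omega J\xi=(\omega\eta)^e$ on $\R^2$. Put
\[
F=e^{ikz}\xi\times\omega e_3=-e^{ikz}(\omega J\xi,0),\qquad u=\mathbb PF=F+\nabla q .
\]
The horizontal part of $u$ is $u_h=-e^{ikz}P_k(\omega\eta)^e$. So \eqref{disp} and its mirror image state that $(\lambda+L_U)\xi\,e^{ikz}=u_h$ in both cores. Since $\lambda+L_U$ is injective by \eqref{res}, $u\neq0$.

Let $\mathfrak LF=U\cdot\nabla F+(\nabla U)^TF$. The flow preserves $\omega$ and the cores, and $(\nabla U)^TJ=-J\nabla U$. Hence $\mathfrak L(\omega J\xi)=\omega JL_U\xi$ on $\R^2$, which gives $(\lambda+\mathfrak L)F=-\omega Ju_h$. Moreover
\[
\mathfrak L\nabla q=\nabla(U\cdot\nabla q),\qquad U\cdot\nabla u+u\cdot\nabla U=\mathfrak Lu+\omega Ju_h .
\]
Thus $\lambda u+U\cdot\nabla u+u\cdot\nabla U=\nabla(\lambda q+U\cdot\nabla q)$, which is \eqref{lin}. Finally, $\curl u=\curl F$ is supported in the closed cores. \qed

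\section{Nonlinear instability}

In this section $\e$ and $k$ are fixed, and constants may depend on them. We use Lagrangian variables to avoid a loss of derivatives, as in \cite{EM,LZ}. The high-order approximate solution follows Grenier \cite{Gr} and Rousset--Tzvetkov \cite{RT}. Its correction from $t=-\infty$ follows \cite{DM}.

Let $\cX(D)$ be the closure of the smooth fields in $C^{m,\alpha}(\overline D)$. Let $\cX$ be the corresponding space of mirror-symmetric three-component fields on $\overline O$. The flow $\Theta_t$ acts on these spaces as a strongly continuous group.

\begin{lemma}[Compactness]\label{compact}
For $l\ge0$ and $\operatorname{Re}\zeta>0$, let $T_l(\zeta)=-(\zeta+L_U)^{-1}\cP_lJ$. Then $T_l(\zeta)^2$ is compact on $\cH$ and on $\cX(D)$. The operator $(\zeta+L_U+\cP_lJ)^{-1}$ on $\cX(D)$ is meromorphic in $\operatorname{Re}\zeta>0$. The solution $\xi$ found in Section 5 belongs to $\cX(D)$.
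\end{lemma}

\begin{proof}
The operator $\cP_0$ maps $\cH$ boundedly into $L^2(D)$. By the transmission estimates it is also bounded on $\cX(D)$. By \eqref{symbol}, $P_l-P_0=l^2(l^2-\Delta)^{-1}(I-P_0)$ for $l>0$. Hence $\cP_l-\cP_0$ gains two derivatives and is compact on both spaces. So it suffices to show that $\cP_0J(\zeta+L_U)^{-1}\cP_0$ is compact.

The field $\cP_0\eta$ is divergence free in $D$. Write it as $\nabla^\perp h$, where $h$ has mean zero and lies in $H^1(D)$, respectively in $C^{m+1,\alpha}(\overline D)$. Since the flow preserves area, \eqref{res} gives
\[
(\zeta+L_U)^{-1}\nabla^\perp h=\nabla^\perp h_1,\qquad h_1=(\zeta+U\cdot\nabla)^{-1}h ,
\]
and $h_1$ is as regular as $h$. On $\partial D$ we have $U\cdot\nabla h_1=h-\zeta h_1$, where $U$ is tangent and does not vanish. So the trace of $h_1$ gains one derivative. Let $h_2$ be the harmonic function in $D$ with boundary values $\omega h_1$. Since $P_0$ annihilates gradients,
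\[
\cP_0J\nabla^\perp h_1=-P_0(\omega\nabla h_1)^e=-P_0(\nabla h_2-h_1\nabla\omega)^e .
\]
The field $\nabla h_2-h_1\nabla\omega$ is bounded in $H^1(D)$, respectively in $C^{m+1,\alpha}(\overline D)$. This proves compactness.

We have $\zeta+L_U+\cP_lJ=(\zeta+L_U)(I-T_l)$, and $\|T_l(\zeta)\|\to0$ as $\zeta\to+\infty$. By the analytic Fredholm theorem, $(I-T_l)^{-1}=(I+T_l)(I-T_l^2)^{-1}$ is meromorphic.

Finally, $I-T_k(\lambda)^2$ has index zero on both spaces. Since $\cX(D)$ is dense in $\cH$,
\[
\dim\ker\nolimits_{\cH}=\dim\operatorname{coker}_{\cH}\le\dim\operatorname{coker}_{\cX(D)}=\dim\ker\nolimits_{\cX(D)} .
\]
So the two kernels coincide. They contain $\xi$, because $\xi=T_k(\lambda)\xi$.
\end{proof}

For $X=\id+\Xi$ with $\Xi\in\cX$ small, define a vorticity field $\mathbf w_X$ by
\[
\int\mathbf w_X\cdot\phi=\int_O\omega\,\partial_zX\cdot\phi(X)\qquad\text{for all test fields }\phi .
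\]
It is divergence free, vanishes outside $X(O)$, and satisfies $\mathbf w_X\circ X=\omega\,\partial_zX/\det DX$. Let
\[
\mathbf v_X=-\Delta^{-1}\curl\mathbf w_X,\qquad \mathcal V(\Xi)=\mathbf v_X\circ X-We_1 .
\]

\begin{lemma}\label{lagr}
The map $\mathcal V$ is analytic from a neighborhood of $0$ in $\cX$ into $\cX$, and it commutes with translations in $z$. Moreover
\begin{gather}
\|\mathbf v_X-v-\mathbb P(\Xi\times\omega e_3)\|_{L^2}\le C\|\Xi\|_{C^1}^{3/2},\label{vX}\\
\mathcal V(0)=U,\qquad D\mathcal V(0)\Xi=\Xi\cdot\nabla U+\mathbb P(\Xi\times\omega e_3).\label{DV}
\end{gather}
If $\Xi(t)$ is a small mild solution in $\cX$ of
\begin{equation}\label{evol}
\partial_t\Xi+U\cdot\nabla\Xi=\mathcal V(\Xi)-U
\end{equation}
and $X_t=\id+\Xi(t)$, then $\mathbf v_{X_t}$ solves the Euler equations in the moving frame.
\end{lemma}

\begin{proof}
Analyticity in $C^{m,\alpha}$ follows from Lemma \ref{analytic}. Smooth fields are mapped to smooth fields, and the construction respects the reflection and the translations in $z$. So $\mathcal V$ takes values in $\cX$.

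Let $X_s$ be a $C^1$ family of embeddings. Integration by parts in $z$ gives
\[
\frac d{ds}\int_O\omega\,\partial_zX_s\cdot\phi(X_s)=\int_O\omega\,(\partial_sX_s\times\partial_zX_s)\cdot(\curl\phi)(X_s).
\]
Hence
\begin{equation}\label{var}
\partial_s\mathbf v_{X_s}=\mathbb PF_s,\qquad F_s=(\partial_sX_s\circ X_s^{-1})\times\mathbf w_{X_s}.
\end{equation}
Take $X_s=\id+s\Xi$. Then $F_s-F_0=O(\|\Xi\|_{C^1}^2)$ on $O\cap X_s(O)$. On the symmetric difference of these two sets, which has measure $O(\|\Xi\|_{C^1})$, we have $F_s-F_0=O(\|\Xi\|_{C^1})$. Integrating \eqref{var} in $s$ gives \eqref{vX}. Formula \eqref{DV} follows by writing
\[
\mathbf v_{X_s}\circ X_s-v=(\mathbf v_{X_s}-v)\circ X_s+(v\circ X_s-v),
\]
dividing by $s$, and letting $s\to0$ in $L^2(O)$.

For a mild solution of \eqref{evol}, put $Z_t=X_t\circ\Theta_t$. Since $\Theta_t$ preserves $\omega\,dx$ and does not act on $z$, we have $\mathbf w_{Z_t}=\mathbf w_{X_t}$. With $\mathbf v=\mathbf v_{X_t}$, equation \eqref{evol} reads
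\begin{equation}\label{traj}
\partial_tZ_t=(\mathbf v-We_1)\circ Z_t .
\end{equation}
Now \eqref{var} gives $\partial_t\mathbf v=\mathbb P((\mathbf v-We_1)\times\curl\mathbf v)$, which is the Euler equation in the moving frame.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonlin}]
Write \eqref{evol} as
\[
\partial_t\Xi=\cL\Xi+\mathcal N(\Xi),\qquad \cL=-U\cdot\nabla+D\mathcal V(0),
\]
where $\mathcal N$ is analytic and vanishes to second order at $0$. Since $D\mathcal V(0)$ is bounded, there is $\nu$ such that $\|e^{t\cL}\|\le Ce^{\nu t}$ for $t\ge0$.

The operator $\cL$ preserves each Fourier mode $e^{ijkz}$, $j\in\mathbb Z$, and is triangular on it. By \eqref{DV}, its horizontal component is $-(L_U+\cP_{|j|k}J)\Xi_h$. Its vertical component is $-U\cdot\nabla\Xi_3$ plus a bounded operator applied to $\Xi_h$. By Lemma \ref{compact} and \eqref{res}, the resolvent $(\zeta-\cL)^{-1}$ is meromorphic in $\operatorname{Re}\zeta>0$ on each mode. With $\xi_3=(\lambda+U\cdot\nabla)^{-1}\hat u_3$, the field
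\[
\Xi_1(t)=e^{\lambda t}\operatorname{Re}\big[e^{ikz}(\xi,\xi_3)\big]\in\cX
\]
solves $\partial_t\Xi_1=\cL\Xi_1$.

Call a function \emph{of order $n$} if it is a finite sum of terms $t^pe^{n\lambda t}G$, where each $G\in\cX$ lies in a single Fourier mode. For such a term with $n\ge1$, the equation $(\partial_t-\cL)\Xi=t^pe^{n\lambda t}G$ has the solution
\[
\Xi(t)=\operatorname*{Res}_{\zeta=n\lambda}\ \frac{p!\,e^{\zeta t}}{(\zeta-n\lambda)^{p+1}}(\zeta-\cL)^{-1}G .
\]
This solution is again of order $n$, whether or not $n\lambda$ is a pole of the resolvent.

Suppose that real functions $\Xi_1,\dots,\Xi_{n-1}$ of orders $1,\dots,n-1$ have been chosen. Insert their sum into the Taylor series of $\mathcal N$, and let $F_n$ collect the terms with the factor $e^{n\lambda t}$. By translation invariance, each multilinear term of the series maps Fourier modes to a Fourier mode. So $F_n$ is of order $n$, and we choose a real solution $\Xi_n$ of order $n$ of $(\partial_t-\cL)\Xi_n=F_n$.

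Fix $N\ge2$ with $N\lambda>\nu$, and let $\Xi^a=\Xi_1+\dots+\Xi_N$. As $t\to-\infty$,
\[
\mathcal E:=\cL\Xi^a+\mathcal N(\Xi^a)-\partial_t\Xi^a=O(e^{(N+1/2)\lambda t})\quad\text{in }\cX .
\]
We seek $\Xi=\Xi^a+R$, where
\[
R(t)=\int_{-\infty}^te^{(t-s)\cL}\big[\mathcal N(\Xi^a+R)-\mathcal N(\Xi^a)+\mathcal E\big](s)\,ds .
\]
Consider the continuous functions $R:(-\infty,t_0]\to\cX$ with $\sup_te^{-N\lambda t}\|R(t)\|\le1$. In this weighted norm, the right side has size $O(e^{\lambda t_0/2})$ and Lipschitz constant $O(e^{\lambda t_0})$. So it has a fixed point when $t_0$ is sufficiently negative. We obtain a mild solution of \eqref{evol} with
\[
\|\Xi(t)-\Xi_1(t)\|_{C^{m,\alpha}}\le Ce^{3\lambda t/2}.
\]

By Lemmas \ref{analytic} and \ref{lagr}, $\mathbf v=\mathbf v_{X_t}$ is a Lipschitz solution of the Euler equations in the moving frame. By \eqref{traj}, $(\det DX_t)\circ\Theta_t$ is independent of $t$. It tends to $1$ as $t\to-\infty$, so $X_t$ preserves volume. This proves (1). Since $\mathbb P(\Xi_1\times\omega e_3)=e^{\lambda t}\operatorname{Re}u$, estimate \eqref{vX} gives (2). The energy is finite because $\omega$ has zero integral, so that $v\in L^2$.

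The field $\operatorname{Re}u$ is nonzero and orthogonal to all $z$-independent fields. By (2), we can fix $t_1\le t_0$ such that the distance of $\mathbf v(t_1)$ from these fields is at least
\[
\delta_0=\tfrac12e^{\lambda t_1}\|\operatorname{Re}u\|_{L^2}.
\]
Starting the solution at time $\lambda^{-1}\ln(\delta/C)$, with $C$ large and fixed, proves the last assertion.
\end{proof}

\end{document}
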